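# The hydrodynamic limit of a locally periodic suspension of rigid particles at fixed volume fraction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the macroscopic dynamics of $N\to\infty$ inertialess rigid particles moving freely in a Stokes fluid, with no smallness assumption on the volume fraction. Earlier derivations of the coupled dynamics require the volume fraction to tend to zero. The particles may have any Lipschitz shapes, and they start near a locally periodic arrangement. The limit is a closed non-Newtonian system in which the viscosity is computed from a microstructure that the flow deforms. We prove convergence at the optimal rate $N^{-1/d}$, and absence of collisions, for as long as the limit system has a smooth solution. Convergence persists under independent Gaussian perturbations of all particles of relative size up to $c(\log N)^{-1/2}$. The proof makes Wiedemann's two-scale transformation method quantitative and treats the transformation as the unknown.

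## 1. Introduction

### 1.1 The problem

Let $d\ge2$ and $\mathbb T=\mathbb R^d/\mathbb Z^d$, and let $Du$ denote the symmetric gradient. Let $S\subset\mathbb T$ be a union of $N$ disjoint rigid particles. Smooth force densities $f_0(t,x)$ and $f_1(t,x)$ act on the fluid and on the particles. Put $f_S=f_01_{S^c}+f_11_S$ and
$$\mathcal V(S)=\Big\{u\in H^1(\mathbb T)^d:\ \int u=0,\ \operatorname{div}u=0,\ Du=0\text{ in }S\Big\}.$$
In the standard inertialess model, each particle moves with the velocity $u(t)\in\mathcal V(S(t))$ defined by
$$2\int Du:D\varphi=\int f_{S(t)}\cdot\varphi\qquad\text{for all }\varphi\in\mathcal V(S(t)).\tag{1}$$
This is the weak form of the Stokes equations with no slip and with balance of forces and torques on each particle.

The problem is to find the limit of this dynamics when the particles have size of order $N^{-1/d}$, so that the volume fraction $\lambda$ stays fixed.

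### 1.2 Previous results

*Prescribed positions.* Duerinckx and Gloria [7, 8] homogenized (1) for a given periodic or random configuration at arbitrary volume fraction. The particles do not move in these results.

*Moving particles.* Jabin and Otto [17], Höfer [14] and Mecherbet [21] treated dilute regimes. Höfer and Schubert [16], for spheres, and Duerinckx [6], for non-spherical particles, captured the first-order correction to the viscosity. They require, respectively, $\lambda\log N\to0$ and $\lambda\log N\ll1$. The recent work [3], which includes inertia, concerns clouds too dilute to affect the limit. Mean-field descriptions fail beyond low order in $\lambda$, because the dynamics depends on the microscopic arrangement [6, 15].

*Fixed volume fraction.* Lévy and Sanchez-Palencia [20] studied locally periodic suspensions by formal asymptotics in 1983. Khruslov [18] derives homogenized equations for moving particles, to our knowledge under hypotheses on the evolving configuration that are not deduced from the initial data. Höfer and Schubert write that they are "unable to control the interparticle distance" at finite volume fraction "even for very short times" [16, §1.2]. Duerinckx calls the coupling of homogenization with the dynamics of the microstructure "a completely open problem" [6, §1.1]; see also [9].

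*Transformation methods.* Following Peter [23], Wiedemann [26] proved that homogenization commutes with prescribed locally periodic changes of variables. Eden [12] recently used such transformations for an osmotic free boundary problem, in which the inclusions deform slightly and stay in their cells.

We solve the coupled problem for locally periodic initial data and for perturbations of such data.

### 1.3 Initial data

Let $K_1,\dots,K_m\subset\mathbb R^d$ be closures of bounded connected Lipschitz domains with connected complements. Assume that all the translates $K_j+k$, $k\in\mathbb Z^d$, are pairwise disjoint, and call their union $K$. For $1/\varepsilon\in\mathbb N$, the set $K^\varepsilon=\varepsilon K\subset\mathbb T$ consists of $N=m\varepsilon^{-d}$ reference particles $K_i^\varepsilon=\varepsilon(K_j+k)$, indexed by $i=(k,j)$.

Let $X^0$ be a smooth diffeomorphism of $\mathbb R^d$ with $X^0-\mathrm{id}$ periodic. Let $\chi^0\in C^\infty(\mathbb T\times\mathbb T)^d$ be such that
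$$\Phi^0(a,y)=\nabla X^0(a)y+\chi^0(a,y)$$
is a diffeomorphism in $y\in\mathbb R^d$ for every $a$. The locally periodic configuration is $\psi^0_\varepsilon(K^\varepsilon)$, where
$$\psi_\varepsilon^0(a)=X^0(a)+\varepsilon\chi^0(a,a/\varepsilon).$$
Thus the lattice, the shapes, the orientations and the concentration may all vary in space. Every volume fraction in $(0,1)$ occurs, for instance with cubes.

We write $x_\varepsilon(t,a)$ for the position under (1) of the solid point with label $a\in K^\varepsilon$, and $u_\varepsilon$ for the velocity field.

### 1.4 The limit system

Let $\mathcal S$ be an $F\mathbb Z^d$-periodic pattern of disjoint particles, and let $\langle\cdot\rangle$ denote the cell average. For a trace-free matrix $A$, let $u_A$ minimize $\langle|Du|^2\rangle$ under the constraints
$$u(z)-Az\ \text{ periodic with mean zero},\qquad \operatorname{div}u=0,\qquad Du=0\text{ in }\mathcal S.$$
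The effective viscosity $\mathbb B$ acts on trace-free symmetric matrices and is defined by $A':\mathbb BA=2\langle Du_{A'}:Du_A\rangle$. Jensen's inequality gives $\mathbb B\ge2$.

The unknowns are a flow $X(t,a)$, with $X-\mathrm{id}$ periodic and $F=\nabla_aX$, translations $z_j(t,a)$, and rotations $R_j(t,a)$. They define the local pattern $\mathcal S(t,a)=\Phi(t,a,K)$ through
$$\Phi(t,a,y+k)=Fk+z_j+R_j\Phi^0(a,y)\qquad(y\in K_j,\ k\in\mathbb Z^d).\tag{2}$$
We require the particles in each pattern to be disjoint. At $x=X(t,a)$, let $\mathbb B$ and $\lambda$ be the viscosity and volume fraction of $\mathcal S(t,a)$, and put $\bar f=(1-\lambda)f_0+\lambda f_1$. The system is
$$\begin{cases}
-\operatorname{div}(\mathbb B\,DU)+\nabla P=\bar f-\int\bar f,\qquad \operatorname{div}U=0,\qquad\int U=0,\\
\partial_tX=U(t,X),\\
\partial_t\Phi=u_A(\Phi)\ \text{ on }K,\qquad A=\nabla U(t,X(t,a)),
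\end{cases}\tag{3}$$
where $u_A$ is computed in $\mathcal S(t,a)$. Initially $X=X^0$, $z_j=0$ and $R_j=I$.

### 1.5 Results

**Theorem A.** *System (3) has a unique maximal smooth solution, defined on an interval $[0,T_*)$ with $T_*>0$. The pressure is unique up to a function of time.*

Fix $T<T_*$ and a radius $\ell$. The error in the microstructure near the label $\varepsilon k$, up to a translation, is
$$e_k(t)=\operatorname{diam}\big\{\varepsilon^{-1}x_\varepsilon(t,\varepsilon k+\varepsilon y)-\Phi(t,\varepsilon k,y):\ y\in K,\ |y|\le\ell\big\}.$$
Constants below may depend on the data, $T$, $\ell$ and $\theta$, but not on $\varepsilon$ or $\delta$.

**Theorem B.** *Let $\theta\in(0,1]$. Suppose that $x_\varepsilon(0)=\psi^0_\varepsilon+w$ on $K^\varepsilon$, where $\|w\|_{W^{1,\infty}(\mathbb T)}\le\delta\le\varepsilon^\theta$. For small $\varepsilon$, the dynamics (1) has a unique solution on $[0,T]$, and distinct particles stay at distance at least $\varepsilon/C$. For all $t\le T$,*
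$$\sup_{a\in K^\varepsilon}|x_\varepsilon(t,a)-X(t,a)|+\|u_\varepsilon(t)-U(t)\|_{L^2}+\Big(\varepsilon^d\sum_ke_k(t)^2\Big)^{1/2}\le C(\varepsilon+\delta).\tag{4}$$
*Moreover, $\max_ke_k(t)\le C\varepsilon^{\theta/2}$.*

In particular, the empirical measure of the particles is within $C(\varepsilon+\delta)$ of $X(t)_\#da$ in the $\infty$-Wasserstein distance. For $\delta\le\varepsilon$ this is the rate $N^{-1/d}$, which no $N$-point measure can improve.

For random data, fix interior points $y_j\in K_j$ and put $a_i=\varepsilon(k+y_j)$. Let $\xi_i=(\zeta_i,\omega_i)$ be independent standard Gaussian vectors in $\mathbb R^d\times\mathfrak{so}(d)$. Displace and rotate each particle by setting
$$x_\varepsilon(0,a)=\psi^0_\varepsilon(a_i)+\varepsilon\delta\zeta_i+e^{\delta\omega_i}\big(\psi^0_\varepsilon(a)-\psi^0_\varepsilon(a_i)\big),\qquad a\in K_i^\varepsilon.\tag{5}$$

**Theorem C.** *There is $c_0>0$ with the following property. If $\delta^2\log N\le c_0$ and $\varepsilon$ is small, then with probability at least $1-\varepsilon$ the dynamics starting from (5) exists on $[0,T]$, the particles stay at distance at least $\varepsilon/C$, and (4) holds.*

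For the model (5), this range of $\delta$ is optimal up to the constant. Indeed, two neighbours overlap initially with probability at least $ce^{-C/\delta^2}$ when $\delta\le1$, and there are $cN$ independent pairs. So overlaps occur with high probability once $\delta^2\log N$ is large.

**Example.** Take spheres of radius $r\varepsilon$, with any $r<1/2$, centred on $\varepsilon\mathbb Z^d$, and let $f_0=f_1=f$ have mean zero. In Eulerian variables, (3) reduces to
$$-\operatorname{div}(\mathbb B_r(F)DU)+\nabla P=f,\qquad\operatorname{div}U=0,\qquad\partial_tF+U\cdot\nabla F=(\nabla U)F,$$
where $\mathbb B_r(F)$ is the viscosity of spheres of radius $r$ centred on $F\mathbb Z^d$. The viscosity remembers the deformation history.

**Scope.** We work on the torus and near locally periodic data. The dilute results cited above allow more general arrangements. We do not treat walls, inertia, or random configurations with disorder of order one.

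### 1.6 Method

As in [26], we pull the problem back to the fixed geometry $K^\varepsilon$ by a map $\psi$, so that the geometry enters only through coefficients depending on $\nabla\psi$. Here $\psi$ is unknown, and it is not exactly locally periodic at positive times.

The main step, Proposition 7, shows that the dynamics is an ODE for $\psi$ with a Lipschitz constant independent of $N$, in a $W^{1,p}$-type norm, for every $2\le p<\infty$. A Calderón–Zygmund estimate takes the place of the sums $N^{-1}\sum_j|x_i-x_j|^{-d}$ that cause the restriction $\lambda\log N\ll1$. For large $p$, this stability controls every particle. The last step follows the consistency and stability scheme of Strang [25], also used for the Cauchy–Born rule [10].

## 2. The Stokes problem in reference coordinates

We write $(\nabla u)_{kl}=\partial_lu_k$ and take divergences row by row. For a matrix $M$, the symbols $M^s$, $M^a$, $M^\circ$ denote its symmetric, skew and trace-free parts, and $\operatorname{cof}M=(\det M)M^{-T}$. Let $\Omega=\mathbb T\setminus K^\varepsilon$.

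Fix smooth bounded connected open sets $O_j\supset K_j$ whose integer translates are pairwise disjoint, and put $O_i^\varepsilon=\varepsilon(O_j+k)$. Each $O_j\setminus K_j$ is a Lipschitz domain. It is connected by the Mayer–Vietoris sequence for the cover $\mathbb R^d=O_j\cup K_j^c$.

An *$L$-transformation* is an orientation-preserving $L$-bi-Lipschitz map $\psi$ of $\mathbb R^d$ whose gradient is $\mathbb Z^d$-periodic. It maps $\mathbb T$ onto a flat torus $\mathbb T_\psi$. Put $S_i=\psi(K_i^\varepsilon)$, $S=\bigcup S_i$ and $S_i^+=\psi(O_i^\varepsilon)$. In this section, constants depend only on $L$ and the reference cell.

The interiors of $S_i$ and the sets $S_i^+\setminus S_i$ are John domains with uniform constants. On a bounded John domain the following hold, with constants depending only on the John constant [5]:

- $\min_{W\text{ skew}}\|\nabla\varphi-W\|_{L^2}\le C\|D\varphi\|_{L^2}$;
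- every $q\in L^2$ of mean zero equals $\operatorname{div}\varphi$ for some $\varphi\in H_0^1$ with $\|\nabla\varphi\|_{L^2}\le C\|q\|_{L^2}$.

**Lemma 1.**

*(a) For $\varphi\in H^1(S_i)^d$ there is $\tilde\varphi_i\in H_0^1(S_i^+)^d$ with $D\tilde\varphi_i=D\varphi$ in $S_i$ and $\|\nabla\tilde\varphi_i\|_{L^2}\le C\|D\varphi\|_{L^2(S_i)}$.*

*(b) If $q\in L^2(\mathbb T_\psi)$ has mean zero and vanishes in $S$, there is $\varphi\in H^1(\mathbb T_\psi)^d$ with $\operatorname{div}\varphi=q$, $D\varphi=0$ in $S$, and $\|\nabla\varphi\|_{L^2}\le C\|q\|_{L^2}$.*

*Proof.* (a) Subtract a rigid field using Korn's inequality. Pull back to $K_j$, subtract the mean, extend to $H_0^1(O_j)$, and push forward.

(b) Let $w=\nabla\Delta^{-1}q$, so that $\|\nabla w\|_{L^2}=\|q\|_{L^2}$. The field $w-\sum_i\tilde w_i$ is rigid on each particle. Each $\operatorname{div}\tilde w_i$ vanishes in $S_i$ and has integral zero. It is therefore the divergence of a field in $H^1_0(S_i^+\setminus S_i)$ with controlled gradient. Add these fields. ∎

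We encode the constitutive laws in the matrix
$$\mathcal R(A,\sigma)=\begin{cases}(\sigma-2A^s)^\circ+\frac1d(\operatorname{tr}A)I&\text{in the fluid},\\ A^s+\sigma^a&\text{in the particles}.\end{cases}$$
The equation $\mathcal R(\nabla u,\sigma)=0$ says that $\operatorname{div}u=0$ and $\sigma=2Du-\pi I$ in the fluid, while $u$ is rigid and $\sigma$ is symmetric in the particles. Extending the stress into the particles is an idea used in [8].

A *field* is a pair $Z=(\nabla v,\Sigma)$ with $v\in H^1(\mathbb T)^d$ and $\Sigma\in L^2(\mathbb T)^{d\times d}$. It corresponds to a velocity $u$ and a stress $\sigma$ on $\mathbb T_\psi$ through
$$v=u\circ\psi,\qquad\Sigma=(\sigma\circ\psi)\operatorname{cof}\nabla\psi.$$
A change of variables gives $\int\Sigma:\nabla(\varphi\circ\psi)=\int\sigma:\nabla\varphi$. We call $Z$ *balanced* if $\operatorname{div}\Sigma=0$, which is equivalent to $\operatorname{div}\sigma=0$. Put
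$$\mathcal R_\psi Z=\mathcal R(\nabla u,\sigma)\circ\psi,\qquad Z_*=(\nabla v,1_\Omega\Sigma),\qquad\Pi_\psi=(0,\operatorname{cof}\nabla\psi).$$
The field $\Pi_\psi$ represents a constant pressure. It is balanced, and $\mathcal R_\psi\Pi_\psi=0$.

The geometry now enters only algebraically. For two $L$-transformations we have, pointwise,
$$|\mathcal R_\psi Z|\le C|Z|,\qquad|\mathcal R_\psi Z-\mathcal R_{\psi'}Z|\le C|\nabla\psi-\nabla\psi'|\,|Z|.\tag{6}$$

**Lemma 2.**

*(i) Let $h\in L^2(\mathbb T_\psi)^{d\times d}$ satisfy $\int\operatorname{tr}h=0$, and let $h^s$ be the symmetric gradient of an $H^1$ field on each particle. There is a balanced $Z$ with $\mathcal R_\psi Z=h\circ\psi$ and $\|Z\|_{L^2}\le C\|h\|_{L^2}$.*

*(ii) For every balanced $Z$ there is $c\in\mathbb R$ with $\|(Z-c\Pi_\psi)_*\|_{L^2}\le C\|\mathcal R_\psi Z\|_{L^2}$.*

*(iii) For every balanced $Z$, one can change $\Sigma$ inside the particles, without changing $\operatorname{div}\Sigma$ or $\mathcal R_\psi Z$, so that for all $i$*
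$$\|\Sigma\|_{L^2(K_i^\varepsilon)}\le C\big(\|Z_*\|_{L^2(O_i^\varepsilon)}+\|\mathcal R_\psi Z\|_{L^2(K_i^\varepsilon)}\big).$$

*Proof.* (i) By Lemma 1(a) and then 1(b), there is $u$ with $Du=h^s$ in $S$, $\operatorname{div}u=\operatorname{tr}h$, and $\|\nabla u\|_{L^2}\le C\|h\|_{L^2}$. On any flat torus, $\|\nabla\varphi\|^2_{L^2}\le2\|D\varphi\|^2_{L^2}$. By Lax–Milgram we can therefore add to $u$ a divergence-free field, rigid on the particles, so that
$$\sigma_0=1_{S^c}(2Du+h)+1_Sh^a$$
is orthogonal to the gradients of all such fields.

By Lemma 1(b) there is $\pi\in L^2(S^c)$ with $\|\pi\|_{L^2}\le C\|h\|_{L^2}$ such that
$$J(\varphi)=\int(\sigma_0-\pi1_{S^c}I):\nabla\varphi$$
vanishes whenever $D\varphi=0$ in $S$. For general $\varphi$ it follows that
$$|J(\varphi)|=\Big|J\Big(\sum_i\tilde\varphi_i\Big)\Big|\le C\|h\|_{L^2}\|D\varphi\|_{L^2(S)}.$$
Hence $J(\varphi)=-\int_S\beta:D\varphi$ for a symmetric $\beta$ with $\|\beta\|_{L^2}\le C\|h\|_{L^2}$. Take $\sigma=\sigma_0-\pi1_{S^c}I+1_S\beta$.

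(ii) The matrix $h=\mathcal R(\nabla u,\sigma)$ satisfies the hypotheses of (i), since $\operatorname{tr}h=\operatorname{div}u$. Subtracting the field from (i), we may assume $h=0$. Then $0=\int\sigma:\nabla u=2\int|Du|^2$. So $\nabla u=0$, and $\sigma=-\pi I$ in the fluid. Testing with the fields of Lemma 1(b) shows that $\pi$ is constant.

(iii) By Korn's inequality, the symmetric gradients form a closed subspace of $L^2(S_i)$. Replace $\sigma^s|_{S_i}$ by its orthogonal projection $D\varphi$ onto that subspace. This changes neither $\operatorname{div}\sigma$ nor $\mathcal R$. Testing $\operatorname{div}\sigma=0$ with $\tilde\varphi_i$ gives
$$\|D\varphi\|_{L^2(S_i)}^2=-\int_{S_i^+\setminus S_i}\sigma:\nabla\tilde\varphi_i-\int_{S_i}\sigma^a:\nabla\tilde\varphi_i.$$
Lemma 1(a) now gives the bound. ∎

## 3. A uniform Calderón–Zygmund estimate

Let $Q_k=\varepsilon(k+[0,1)^d)$. Write $\langle g\rangle_{p,B}=(|B|^{-1}\int_B|g|^p)^{1/p}$. Let $[g]$ be the function equal to $\langle g\rangle_{2,Q_k}$ on $Q_k$. For $2\le p\le\infty$ define
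$$\|g\|_p=\|[g]\|_{L^p(\mathbb T)},\qquad\|w\|_{1,p}=\Big(\varepsilon^d\sum_k\|w\|_{W^{1,\infty}(Q_k)}^p\Big)^{1/p},$$
with the maximum when $p=\infty$. Then
$$\|g\|_\infty\le\varepsilon^{-d/p}\|g\|_p,\qquad\|w\|_{1,\infty}\le\varepsilon^{-d/p}\|w\|_{1,p}.\tag{7}$$
Translations are uniformly bounded in $\|\cdot\|_p$, and $\nabla\Delta^{-1}$ is convolution with an $L^1(\mathbb T)$ kernel. So for $g$ of mean zero,
$$\|\nabla\Delta^{-1}g\|_p\le C\|g\|_p,\qquad\|g\|_p\le C\|\nabla g\|_p.\tag{8}$$

We first prove a large-scale Lipschitz estimate of Avellaneda–Lin type [2]. As in [1, 22], we use that lattice differences of solutions are solutions. Write $\mathsf d_lg=g(\cdot+\varepsilon\mathbf e_l)-g$, where $\mathbf e_l$ is the $l$-th unit vector. Let $\Lambda$ be a large constant depending only on the reference cell.

**Lemma 3.** *Let $\psi$ be an $L$-transformation with $\varepsilon\mathbb Z^d$-periodic gradient. Let $B$ be a ball of radius $r\in[\Lambda\varepsilon,1/20]$. If $Z$ is balanced and $\mathcal R_\psi Z=0$ in $3B$, then*
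$$\sup_{2B}[Z_*]\le C\langle Z_*\rangle_{2,3B}.$$

*Proof.* Let $B_s$ be the concentric ball of radius $s$, and put $b=r/(2d)$. We claim that if $Z$ is balanced and $\mathcal R_\psi Z=0$ in $B_s$, where $2r\le s\le3r$, then
$$\|\mathsf d_lZ_*\|_{L^2(B_{s-b})}\le C\gamma,\qquad\text{where }\gamma=\frac\varepsilon r\|Z_*\|_{L^2(B_s)}.\tag{9}$$

By Lemma 2(iii) we may assume $\|Z\|_{L^2(B_{s-b/4})}\le C\|Z_*\|_{L^2(B_s)}$. Take a cutoff $\vartheta$ equal to $1$ on $B_{s-b}$ and supported in $B_{s-b/2}$, with $|\nabla^j\vartheta|\le Cr^{-j}$ for $j=1,2$. Then $\|\mathsf d_lv\otimes\nabla\vartheta\|_{L^2}\le C\gamma$.

Let $\varphi\in H^1(\mathbb T)^d$, normalized to have mean zero on $B_s$. Use $\operatorname{div}\mathsf d_l\Sigma=0$, move the difference to the other factor, and apply Poincaré's inequality:
$$\Big|\int\vartheta\,\mathsf d_l\Sigma:\nabla\varphi\Big|=\Big|\int\mathsf d_l\Sigma:(\varphi\otimes\nabla\vartheta)\Big|\le\varepsilon\|\Sigma\|_{L^2(B_{s-b/4})}\|\nabla(\varphi\otimes\nabla\vartheta)\|_{L^2}\le C\gamma\|\nabla\varphi\|_{L^2}.$$
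So $\operatorname{div}(\vartheta\,\mathsf d_l\Sigma)=\operatorname{div}H$ for some $H$ with $\|H\|_{L^2}\le C\gamma$. The field
$$\big(\nabla(\vartheta\,\mathsf d_lv),\ \vartheta\,\mathsf d_l\Sigma-H\big)=\vartheta\,\mathsf d_lZ+(\mathsf d_lv\otimes\nabla\vartheta,-H)$$
is balanced. Since $\mathcal R_\psi$ commutes with $\mathsf d_l$, its image under $\mathcal R_\psi$ has norm at most $C\gamma$. Lemma 2(ii) gives $\|(\vartheta\,\mathsf d_lZ-c\Pi_\psi)_*\|_{L^2}\le C\gamma$ for some $c$. Restricting to $\Omega\setminus B_s$, whose measure is bounded below, gives $|c|\le C\gamma$. This proves (9).

The field $\mathsf d_lZ$ satisfies the hypotheses of the claim in $B_{s-b}$. Iterating gives
$$\|\mathsf d^\alpha Z_*\|_{L^2(B_{5r/2})}\le C(\varepsilon/r)^{|\alpha|}\|Z_*\|_{L^2(3B)}\qquad\text{for }\alpha\in\{0,1\}^d.$$
Each cell meeting $2B$ lies in a cube of $n^d$ cells contained in $B_{5r/2}$, with $n$ comparable to $r/\varepsilon$. Every sequence $g_1,\dots,g_n$ in a Hilbert space satisfies
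$$\max_k|g_k|^2\le\frac2n\sum_k|g_k|^2+2n\sum_k|g_{k+1}-g_k|^2.$$
Apply this in each of the $d$ directions to $k\mapsto Z_*(\varepsilon k+\varepsilon\,\cdot)\in L^2([0,1)^d)$. The result follows. ∎

We use the following real-variable theorem of Caffarelli and Peral [4]. This form is a special case of Shen's [24, Theorem 3.2.3].

> Let $2<p<q$ and $C_1\ge1$. There are $\eta_0>0$ and $C$, depending only on $d,p,q,C_1$, with the following property. Let $g,h\ge0$ be bounded. Suppose that for each ball $B$ of radius at most $r_0$ there are $g_1,g_2\ge0$ with $g\le g_1+g_2$ on $2B$ and
> $$\langle g_1\rangle_{2,2B}\le C_1\langle h\rangle_{2,4B}+\eta_0\langle g\rangle_{2,4B},\qquad\langle g_2\rangle_{q,2B}\le C_1\big(\langle g\rangle_{2,4B}+\langle h\rangle_{2,4B}\big).$$
> Then $\langle g\rangle_{p,B_0}\le C(\langle g\rangle_{2,4B_0}+\langle h\rangle_{p,4B_0})$ for every ball $B_0$ of radius $r_0$.

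**Proposition 4.** *Let $2\le p<\infty$ and $r_0\le1/20$. There is $\eta=\eta(p,L)>0$ such that the following holds. Let $\psi$ be an $L$-transformation. Suppose that for each $a_0$ there is an $L$-transformation $\psi_{a_0}$ with $\varepsilon\mathbb Z^d$-periodic gradient such that $|\nabla\psi-\nabla\psi_{a_0}|\le\eta$ on $B_{4r_0}(a_0)$. Then for every field $Z$ with $\operatorname{div}\Sigma\in L^2$ there is $c\in\mathbb R$ with*
$$\|(Z-c\Pi_\psi)_*\|_p\le C(p,L,r_0)\big(\|\mathcal R_\psi Z\|_p+\|\operatorname{div}\Sigma\|_p\big).$$

*Proof.* Subtract $\nabla\Delta^{-1}\operatorname{div}\Sigma$ from $\Sigma$. By (6) and (8), it then suffices to treat balanced $Z$. Subtract $c\Pi_\psi$ as in Lemma 2(ii), and modify $\Sigma$ as in Lemma 2(iii). Put $g=[Z_*]$ and $h=[\mathcal R_\psi Z]$. Then $\|g\|_{L^2}\le C\|h\|_{L^2}$, which settles $p=2$. For $p>2$ we verify the real-variable hypotheses with $q=p+1$.

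If $B$ has radius less than $\Lambda\varepsilon$, take $g_1=0$ and $g_2=g$. Every cell meeting $2B$ fills a fixed fraction of $4B$, so $\sup_{2B}g\le C\langle g\rangle_{2,4B}$.

Otherwise let $a_0$ be the centre of $B$. Let $B'$ be the union of $3B$ and the reference particles that meet it. Apply Lemma 2(i), for the transformation $\psi_{a_0}$, to find a balanced $Z_1$ with
$$\mathcal R_{\psi_{a_0}}Z_1=1_{B'}\mathcal R_{\psi_{a_0}}Z+c'1_{\Omega\setminus B'}I.$$
Here $c'$ is chosen to satisfy the trace condition, so $|c'|\le C\|\mathcal R_{\psi_{a_0}}Z\|_{L^2(B')}$. By (6) and Lemma 2(iii),
$$\|Z_1\|_{L^2}\le C\|\mathcal R_{\psi_{a_0}}Z\|_{L^2(B')}\le C\|h\|_{L^2(4B)}+C\eta\|g\|_{L^2(4B)}.$$
Take $g_1=[(Z_1)_*]$ and $g_2=[(Z-Z_1)_*]$. The last estimate gives the condition on $g_1$ once $C\eta\le\eta_0$. Lemma 3, applied to $Z-Z_1$, gives the condition on $g_2$.

Covering $\mathbb T$ by balls of radius $r_0$ gives $\|g\|_{L^p}\le C(\|g\|_{L^2}+\|h\|_{L^p})\le C\|h\|_{L^p}$. ∎

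## 4. The limit system

A *cell map* is a smooth orientation-preserving diffeomorphism of $\mathbb R^d$ of the form $\Theta(y)=Fy+\text{periodic}$.

**Lemma 5.** *For the pattern $\mathcal S=\Theta(K)$ and trace-free $A$, there is a unique periodic divergence-free $\sigma_A$ such that $\mathcal R(\nabla u_A,\sigma_A)=0$, $\langle\operatorname{tr}\sigma_A\rangle=0$, and $\sigma_A$ is a symmetric gradient in each particle. It satisfies $\langle\sigma_A\rangle=\mathbb BA^s$.*

*If $\Theta$ depends smoothly on finitely many parameters, then so do $u_A\circ\Theta-AFy\in H^1(\mathbb T)$ and $\sigma_A\circ\Theta\in L^2(\mathbb T)$.*

*Proof.* All integrals are over one cell. Let $\pi$ range over a closed complement of the constants in $L^2(\mathcal S^c)$. Let $\kappa$ range over a closed complement of the particlewise rigid fields in $H^1(\mathcal S)^d$. Put
$$\mathfrak b(\varphi;\pi,\kappa)=-\int_{\mathcal S^c}\pi\operatorname{div}\varphi+\int_{\mathcal S}D\kappa:D\varphi.$$
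We seek $u=Az+\text{periodic}$, modulo constants, and $(\pi,\kappa)$ such that
$$2\int Du:D\varphi+\mathfrak b(\varphi;\pi,\kappa)=0,\qquad\mathfrak b(u;\pi',\kappa')=0$$
for all periodic $\varphi$ and all $(\pi',\kappa')$.

The form $2\int Du:D\varphi$ is coercive on periodic fields modulo constants. The form $\mathfrak b$ satisfies the inf-sup condition. To see this, test with $\sum_j\tilde\kappa_j-M\varphi_\pi$, where $M$ is large and $\varphi_\pi$ is given by Lemma 1(b) for $\pi$ minus its mean over the fluid. This yields $\mathfrak b\ge c(\|D\kappa\|_{L^2}^2+\|\pi\|_{L^2}^2)$. Hence the saddle-point operator is an isomorphism.

The second equation gives $Du=0$ in $\mathcal S$. Since $\int\operatorname{div}u=0$, it also gives $\operatorname{div}u=0$. So $u=u_A$ up to a constant. The stress $\sigma_A$ is $2Du-\pi1_{\mathcal S^c}I+1_{\mathcal S}D\kappa$, corrected by a constant multiple of $I$. Conversely, every stress as in the statement gives a solution of the saddle-point problem after adding a multiple of $I$. This proves uniqueness. For trace-free $A'$,
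$$A':\langle\sigma_A\rangle=\langle\nabla u_{A'}:\sigma_A\rangle=2\langle Du_{A'}:Du_A\rangle,$$
which identifies the mean.

Finally, pull the saddle-point problem back by $\Theta$. The two complements can be kept fixed in the reference cell near a given parameter. We obtain a smooth family of isomorphisms between fixed Hilbert spaces, and their inverses are smooth too. ∎

**Extension of a solution to the whole cell.** Consider a smooth solution of (3) on $[0,T]$. Note that $\partial_tF=AF$. Put $G_j=z_j+R_j\Phi^0(a,\cdot)$, which is a diffeomorphism of $\mathbb R^d$. By compactness there are cutoffs $\vartheta_j$, equal to $1$ on $K_j$, such that the sets $Fk+G_j(\operatorname{supp}\vartheta_j)$ are pairwise disjoint for every $(t,a)$. Define
$$\beta(z)=Az+\sum_{j,k}\big(\vartheta_j\,(\partial_tG_j-AG_j)\big)\big(G_j^{-1}(z-Fk)\big).$$
Solve $\partial_t\Phi=\beta(\Phi)$ with $\Phi(0)=\Phi^0$. On $K$ the map (2) solves this equation, so the two definitions of $\Phi$ agree there. Since $\beta(z+Fk)=\beta(z)+\partial_tF\,k$, we obtain a smooth family of cell maps
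$$\Phi(t,a,y)=F(t,a)y+\chi(t,a,y).\tag{10}$$
No smallness of the deformation is needed.

**Proof of Theorem A.** We use the Lagrangian ODE method of Ebin and Marsden [11].

Let $\mathcal P$ be the set of parameters $(a,F,(z_j,R_j)_j)$, with arbitrary matrices $R_j$, for which (2) extends to a cell map. This set is open, and the extension can locally be chosen smooth in the parameters. Indeed, starting from one extension, add the increment of $Fy$. Then add, periodically, the increments of $z_j+R_j\Phi^0(a,y)-Fy$ multiplied by cutoffs supported in $O_j$ and equal to $1$ on $K_j$. The change in the gradient is uniformly small, so the result is again a cell map.

Write $u_A(z)=V_j+W_jz$ on the $j$-th particle, with $W_j$ skew. By Lemma 5, the quantities $\mathbb B$, $\lambda$, $V_j$ and $W_j$ are smooth on $\mathcal P$.

Consider the open set of states $(X-\mathrm{id},(z_j,R_j)_j)\in C^{1,1/2}(\mathbb T)\times C^{1/2}(\mathbb T)$ whose parameters lie in $\mathcal P$ for every $a$. For such a state, $X$ is a proper local diffeomorphism, hence a diffeomorphism. In the variables $\hat U=U\circ X$ and $\hat P=P\circ X$, the Stokes operator of (3) is
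$$(\hat U,\hat P)\mapsto\Big(\operatorname{div}\big[(\mathbb B(\nabla\hat UF^{-1})^{s\circ}-\hat PI)\operatorname{cof}F\big],\ \nabla\hat U:\operatorname{cof}F,\ \int\hat U\det F\Big).$$
By Schauder theory for Stokes systems with coercive Hölder coefficients [13], it is an isomorphism from $C^{1,1/2}\times C_0^{1/2}$ onto $(\operatorname{div}C^{1/2})\times C^{1/2}_0\times\mathbb R^d$. The subscript $0$ denotes mean zero. The operator depends smoothly on the state. So (3) is an ODE with smooth right-hand side in a Banach space:
$$\dot X=\hat U,\qquad\dot z_j=V_j+W_jz_j,\qquad\dot R_j=W_jR_j.$$
It has a unique maximal solution, and the $R_j$ remain rotations.

The translate of this solution by $a\mapsto a+h$ solves the same kind of ODE, with initial data and coefficients that depend smoothly on $h$. Smooth dependence on $h$ shows that the solution is smooth in $(t,a)$. Conversely, every smooth solution of (3) takes values in $\mathcal P$ by (10), so it coincides with this one. ∎

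## 5. The approximate solution

From now on $t\le T$ and $\varepsilon$ is small. For $g(t,a,y)$ write $g^\varepsilon(t,a)=g(t,a,a/\varepsilon)$. Suppose that $g$ is smooth in $(t,a)$ with values in $L^2(\mathbb T_y)$. Expanding in a Fourier series in $a$ shows that $g^\varepsilon$ is well defined, obeys the chain rule, and satisfies $\|g^\varepsilon\|_\infty\le C$ and $\|\mathsf d_lg^\varepsilon\|_\infty\le C\varepsilon$.

Define
$$\bar\psi=X+\varepsilon\chi^\varepsilon,\qquad\psi_{a_0}=\varepsilon\Phi(t,a_0,\cdot/\varepsilon).$$
Then $\bar\psi(0)=\psi^0_\varepsilon$. The maps $\psi_{a_0}$ are uniformly bi-Lipschitz, and
$$\nabla\bar\psi=(\nabla_y\Phi)^\varepsilon+O(\varepsilon),\qquad|\nabla\bar\psi(a)-\nabla\psi_{a_0}(a)|\le C(|a-a_0|+\varepsilon).\tag{11}$$
The maps $\bar\psi(t)$ are also uniformly bi-Lipschitz. For pairs of points closer than a small fixed distance this follows from (11). For the other pairs it follows from $\bar\psi=X+O(\varepsilon)$.

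Consequently there is $L$, and for each $p\in[2,\infty)$ there is $\eta_p>0$, with the following property. Every $\psi$ with $\psi-\mathrm{id}$ periodic and
$$\|\psi-\bar\psi(t)\|_{1,\infty}<\eta_p\tag{12}$$
is an $L$-transformation and satisfies the hypothesis of Proposition 4, with $r_0$ independent of $\varepsilon$ and $t$.

For such $\psi$, with $S=\psi(K^\varepsilon)$, the force in reference coordinates is
$$b_t[\psi]=\Big(f_S(t,\psi)-\int f_S(t,x)\,dx\Big)\det\nabla\psi.$$

**Definition.** A triple $(\psi,v,\Sigma)$, with $Z=(\nabla v,\Sigma)$, is a *$\rho$-state at time $t$* if:

- **(S1)** $\|\mathcal R_\psi Z\|_\infty+\|\operatorname{div}\Sigma+b_t[\psi]\|_\infty+|\int v\det\nabla\psi|\le\rho$;
- **(S2)** on each $K_i^\varepsilon$ there is a constant skew matrix $W_i$ with $|\nabla v-W_i\nabla\psi|\le\rho$ almost everywhere;
- **(S3)** $\int_\Omega\Sigma:\nabla\psi=0$.

Condition (S3) fixes the constant in the pressure.

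Every $\psi$ satisfying (12) has a $0$-state. To construct it, apply Lemma 2(i) to $h=\mathcal R(0,H)$ with $H=\nabla\Delta^{-1}(f_S-\int f_S)$, subtract $H$ from the stress, and adjust the constants in velocity and pressure. Testing with $\mathcal V(S)$ shows that $v\circ\psi^{-1}$ is the solution of (1). By Lemma 2(ii) and (S3), $Z_*$ is unique. It satisfies $\|Z_*\|_2\le C$, and hence
$$\|Z_*\|_\infty\le C\varepsilon^{-d/2}.\tag{13}$$

**Lemma 6.** *There are $\bar v$ and $\bar\Sigma$ such that $(\bar\psi,\bar v,\bar\Sigma)$ is a $C\varepsilon$-state at each time and $\partial_t\bar\psi=\bar v$ on $K^\varepsilon$. Moreover,*
$$\begin{gathered}\|\bar Z\|_\infty+\|\partial_t\bar Z\|_\infty+\|\partial_t\bar\psi\|_{1,\infty}\le C,\\ \|\bar v-U\circ X\|_\infty+\|\mathsf d_l\bar Z\|_\infty+\|\mathsf d_l\bar\psi\|_{1,\infty}+\|\mathsf d_l\partial_t\bar\psi\|_{1,\infty}\le C\varepsilon.\end{gathered}\tag{14}$$

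*Proof.* With $A=\nabla U(t,X(t,a))$, put
$$v_1=u_A\circ\Phi-AFy,\qquad\Sigma_0=\big(\sigma_A\circ\Phi-P(t,X)I\big)\operatorname{cof}\nabla_y\Phi.$$
Thus $v_1$ is the pulled-back corrector plus $A\chi$. This is the transformation rule for gradients from [26]. By Lemma 5, $v_1$ and $\Sigma_0$ are smooth in $(t,a)$ with values in $H^1$ and $L^2$ respectively.

*Velocity.* Set $\bar v=U\circ X+\varepsilon v_1^\varepsilon$. The last equation of (3) says that $\partial_t\chi=v_1$ on $K$. Hence $\partial_t\bar\psi=\bar v$ on $K^\varepsilon$.

On $K_j+k$ we have $\partial_t\nabla_y\Phi=W_j(t,a)\nabla_y\Phi$. Together with (11) and its time derivative, this gives (S2) with $W_i=W_j(t,\varepsilon k)$. Also $\bar v=U\circ\bar\psi+O(\varepsilon)$ in $L^2$, so $\int\bar v\det\nabla\bar\psi=\int U+O(\varepsilon)=O(\varepsilon)$.

*Stress.* We have $\operatorname{div}_y\Sigma_0=0$. Therefore
$$\Big(\int\Sigma_0\,dy\Big)F^T=\int\Sigma_0(\nabla_y\Phi)^Tdy=\det F\,(\mathbb BA^s-PI).$$
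So the mean of $\Sigma_0$ is $(\mathbb BA^s-PI)\operatorname{cof}F$, the pull-back of the macroscopic stress. Put
$$b_0=\Big(1_{K^c}(y)f_0(t,X)+1_K(y)f_1(t,X)-\int\bar f\Big)\det\nabla_y\Phi.$$
The first equation of (3) says that $\operatorname{div}_a\Sigma_0+b_0$ has mean zero in $y$. Let $H=\nabla_y\Delta_y^{-1}(\operatorname{div}_a\Sigma_0+b_0)$ and
$$\bar\Sigma=\Sigma_0^\varepsilon-\varepsilon H^\varepsilon+c_\varepsilon(t)\operatorname{cof}\nabla\bar\psi.$$
Here $c_\varepsilon(t)$ is determined by (S3). It and its time derivative are bounded. The chain rule gives
$$\operatorname{div}\bar\Sigma=-b_0^\varepsilon-\varepsilon(\operatorname{div}_aH)^\varepsilon.$$
By (11), and a Riemann sum for the mean force, $b_t[\bar\psi]=b_0^\varepsilon+O(\varepsilon)$ uniformly.

*Constitutive law.* In the norm $\|\cdot\|_\infty$,
$$\bar Z=\big(\nabla_y(u_A\circ\Phi),\Sigma_0\big)^\varepsilon+c_\varepsilon\Pi_{\bar\psi}+O(\varepsilon).$$
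The first term satisfies the constitutive law exactly when the gradient of the transformation is taken to be $(\nabla_y\Phi)^\varepsilon$. By (11), $\|\mathcal R_{\bar\psi}\bar Z\|_\infty\le C\varepsilon$. This proves (S1). The bounds (14) follow from the formulas. ∎

## 6. Stability and the proof of Theorem B

### The transformation attached to a configuration

Choose a smooth nonnegative partition of unity $(\vartheta_i)$ consisting of $\varepsilon$-scaled lattice translates of $m$ fixed compactly supported functions, with $\vartheta_i=1$ on $K_i^\varepsilon$. Fix bounded linear extension operators $W^{1,\infty}(K_j)\to W^{1,\infty}(\mathbb R^d)$ that preserve constants. Let $E_i$ be their rescaled translates, and put
$$Ew=\sum_i\vartheta_i\,E_i(w|_{K_i^\varepsilon}).$$
Then $Ew=w$ on $K^\varepsilon$. The operator $E$ preserves constants and commutes with translations by $\varepsilon\mathbb Z^d$. On $Q_k$,
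$$|Ew|+\varepsilon|\nabla Ew|\le C\max_i\ \sup_{K_i^\varepsilon}\big(|w|+\varepsilon|\nabla w|\big),\tag{15}$$
where the maximum is over the particles within distance $C\varepsilon$ of $Q_k$.

Suppose that $w\in H^1(\mathbb T)$ is Lipschitz on each particle. Apply (15) to $w$ minus its mean over a ball of radius $C\varepsilon$, and use Poincaré's inequality. For $2\le p\le\infty$ this gives
$$\|Ew\|_{1,p}\le C\Big(\|w\|_p+\|\nabla w\|_p+\Big(\varepsilon^d\sum_i\|\nabla w\|^p_{L^\infty(K_i^\varepsilon)}\Big)^{1/p}\Big).\tag{16}$$

To the particle positions $x_\varepsilon(t)$ we attach the transformation
$$\psi(t)=\bar\psi(t)+E\big(x_\varepsilon(t)-\bar\psi(t)\big).\tag{17}$$
It equals $x_\varepsilon(t)$ on $K^\varepsilon$. While (12) holds, the dynamics (1) therefore reads
$$\partial_t\psi=\partial_t\bar\psi+E(v-\bar v),\tag{18}$$
where $v$ is the velocity of the $0$-state of $\psi(t)$.

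### The Lipschitz estimate

**Proposition 7.** *Let $2\le p<\infty$ and $\rho\le1$. Let $(\psi,v,\Sigma)$ be a $0$-state and $(\psi',v',\Sigma')$ a $\rho$-state at time $t$. Suppose that both satisfy (12), and that $\|Z'_*\|_\infty\le M$. Then*
$$\|(Z-Z')_*\|_p+\|v-v'\|_p+\|E(v-v')\|_{1,p}\le C(p,M)\big(\|\psi-\psi'\|_{1,p}+\rho\big).$$

*Proof.* Put $\gamma=\|\psi-\psi'\|_{1,p}+\rho$ and $w=v-v'$.

*Step 1: gradient and stress.* Apply Lemma 2(iii) to the balanced field $(\nabla v',\Sigma'-\nabla\Delta^{-1}\operatorname{div}\Sigma')$, and use (8) with $p=\infty$. After changing $\Sigma'$ inside the particles we have $\|Z'\|_\infty\le C$. This change does not affect (S1)–(S3) or $Z'_*$. By (6) and the formula for $b_t$,
$$\|\mathcal R_\psi(Z-Z')\|_p=\|\mathcal R_\psi Z'\|_p\le C\gamma,\qquad\|\operatorname{div}(\Sigma-\Sigma')\|_p\le C\gamma.$$
Proposition 4 gives $\|(Z-Z'-c\Pi_\psi)_*\|_p\le C\gamma$ for some $c$. Contract the stress component with $\nabla\psi$, integrate over $\Omega$, and use (S3) for both states:
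$$c\,d\int_\Omega\det\nabla\psi=\int_\Omega\Sigma':(\nabla\psi'-\nabla\psi)+O(\gamma)=O(\gamma).$$
Hence $\|(Z-Z')_*\|_p\le C\gamma$.

*Step 2: mean velocity.* Both Jacobians have integral $1$. So (S1) and Poincaré's inequality give
$$\int w\det\nabla\psi=\int\Big(v'-\int v'\Big)(\det\nabla\psi'-\det\nabla\psi)+O(\rho)=O(\gamma).$$
By (8) and Step 1, $\|w-\int w\|_p\le C\gamma$. Together these give $\|w\|_p\le C\gamma$.

*Step 3: the particles.* By (S2) we have $|W_i'|\le C$, and on $K_i^\varepsilon$
$$\nabla w=(W_i-W_i')\nabla\psi+W_i'(\nabla\psi-\nabla\psi')+O(\rho).$$
Since $|(\nabla\psi)^{-1}|\le C$, we can solve for the constant matrix $W_i-W_i'$ and average over $K_i^\varepsilon$. Substituting back gives
$$\|\nabla w\|_{L^\infty(K_i^\varepsilon)}\le C\big(\langle\nabla w\rangle_{2,K_i^\varepsilon}+\|\nabla\psi-\nabla\psi'\|_{L^\infty(K_i^\varepsilon)}+\rho\big).$$
Now (16) gives $\|Ew\|_{1,p}\le C\gamma$. ∎

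A $0$-state at time $t'$ is a $C|t-t'|$-state at time $t$. So Proposition 7 and (13) show that, for fixed $\varepsilon$, the particle velocities and $Z_*$ are locally Lipschitz functions of time and of the rigid positions of the particles. Hence (1) has a unique solution for as long as (12) holds.

Call a family of $\rho$-states on $[0,t_1]$ a *$\rho$-trajectory* if $\psi-\mathrm{id}$ is $C^1$ in time with values in $W^{1,\infty}$, and (18) holds up to an error at most $\rho$ in $\|\cdot\|_{1,\infty}$. Solutions of (1) give $0$-trajectories. Lemma 6 gives a $C\varepsilon$-trajectory.

**Corollary 8.** *Let $\psi$ be a $0$-trajectory and $\psi'$ a $\rho$-trajectory on $[0,t_1]\subset[0,T]$, with $\rho\le1$. Suppose that both satisfy (12) and that $\|Z'_*\|_\infty\le M$ throughout. Then on $[0,t_1]$,*
$$\|\psi-\psi'\|_{1,p}+\|(Z-Z')_*\|_p+\|v-v'\|_p\le C(p,M)\big(\|\psi(0)-\psi'(0)\|_{1,p}+\rho\big).$$

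*Proof.* By (18) and Proposition 7, $\|\partial_t(\psi-\psi')\|_{1,p}\le C(\|\psi-\psi'\|_{1,p}+\rho)$. Apply Gronwall's lemma, and then Proposition 7 again. ∎

### Proof of Theorem B

Take $p=2d/\theta$. By (16), $\|\psi(0)-\bar\psi(0)\|_{1,\infty}\le C\delta$, so (12) holds initially. As long as it holds, Corollary 8 with $\psi'=\bar\psi$ gives
$$\|\psi-\bar\psi\|_{1,p}+\|v-\bar v\|_p\le C(\varepsilon+\delta).\tag{19}$$
By (7), $\|\psi-\bar\psi\|_{1,\infty}\le C\varepsilon^{\theta/2}$. This is less than $\eta_p/2$ for small $\varepsilon$. By continuity, the solution exists and satisfies (12) on all of $[0,T]$. Since $\psi$ is $L$-bi-Lipschitz, the gaps between particles are at least $\varepsilon/C$.

As $p>d$, Morrey's inequality and (19) give $\|\psi-X\|_{L^\infty}\le C(\varepsilon+\delta)$. By (14) and (19),
$$\|u_\varepsilon-U\|_{L^2}\le C\|v-U\circ\psi\|_{L^2}\le C(\varepsilon+\delta).$$
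Finally, integrating (11) along segments gives
$$e_k\le C\big(\varepsilon+\|\nabla(\psi-\bar\psi)\|_{L^\infty(B_{\ell\varepsilon}(\varepsilon k))}\big).$$
This yields both bounds on $e_k$. ∎

## 7. Proof of Theorem C

When $\delta$ is only logarithmically small, (7) loses too much. We replace it by Gaussian concentration [19]: if $G$ is an $\mathsf L$-Lipschitz function of a standard Gaussian vector, then $\mathbf P(G>\mathbf EG+s)\le e^{-s^2/(2\mathsf L^2)}$.

Fix $p=2d$ and $\eta=\frac14\min(\eta_2,\eta_p)$. For a family indexed by cells or particles, write $\|\xi\|_q=(\varepsilon^d\sum_i|\xi_i|^q)^{1/q}$, and let $|\xi|$ be its Euclidean norm. Let $\psi^\xi$ and $Z^\xi$ describe the solution with data (5). Define the error in cell $k$ by
$$g_k(t,\xi)=\|\psi^\xi(t)-\bar\psi(t)\|_{W^{1,\infty}(Q_k)}+\big\langle(Z^\xi(t)-\bar Z(t))_*\big\rangle_{2,Q_k}.$$
We also switch the perturbation on gradually: for $t\in[-1,0]$, put $g_k(t,\xi)=g_k(0,(1+t)\xi)$. These functions are defined and continuous until $\|\psi^\xi-\bar\psi\|_{1,\infty}$ reaches $4\eta$.

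Let $\mathcal G(t)$ be the set of $\xi$ such that
$$\|\xi\|_p\le\mathbf E\|\xi\|_p+1\qquad\text{and}\qquad\max_kg_k(s,\xi)\le2\eta\ \text{ for all }s\in[-1,t].$$
The expectation here is bounded uniformly in $\varepsilon$. On $\mathcal G(t)$, the norm $\|Z^\xi_*\|_\infty$ is bounded up to time $t$ by a constant $M$ independent of $\varepsilon$.

**Step 1: deterministic estimates.** Let $(\tau_l\xi)_{k,j}=\xi_{k+\mathbf e_l,j}$ be the shift. We claim that
$$\|g(t,\xi)\|_p\le C(\varepsilon+\delta)\qquad\text{if }\xi\in\mathcal G(t),\tag{20}$$
$$|g_k(t,\xi)-g_k(t,\xi')|\le C\delta|\xi-\xi'|\qquad\text{if }\xi,\xi'\in\mathcal G(t),\tag{21}$$
$$\|g_{\cdot+\mathbf e_l}(t,\xi)-g_\cdot(t,\tau_l\xi)\|_p\le C\varepsilon\qquad\text{if }\xi,\tau_l\xi\in\mathcal G(t),\tag{22}$$
$$|g_k(s,\xi)-g_k(s',\xi)|\le C\varepsilon^{-d/2}|s-s'|\qquad\text{if }\xi\in\mathcal G(t),\ s,s'\le t.\tag{23}$$
We prove (20)–(22) for $t\ge0$. For $t<0$ the same arguments apply at time $0$ to $(1+t)\xi$.

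Put $w^\xi=x_\varepsilon(0)-\psi^0_\varepsilon$. The exponential is Lipschitz on skew matrices, so (15) gives
$$\|E(w^\xi-w^{\xi'})\|_{1,q}\le C\delta\|\xi-\xi'\|_q\qquad(q=2,p).\tag{24}$$
Corollary 8 with $\psi'=\bar\psi$ now gives (20). Corollary 8 with exponent $2$ and $\psi'=\psi^{\xi'}$, followed by (7), gives (21), because $\varepsilon^{-d/2}\|\xi-\xi'\|_2=|\xi-\xi'|$.

For (22), relabel the particles by setting $\psi'(t,a)=\psi^\xi(t,a+\varepsilon\mathbf e_l)$, and shift $v^\xi$ and $\Sigma^\xi$ in the same way. This gives $0$-states. They satisfy (18) up to the error $(\mathrm{Id}-E)\mathsf d_l\partial_t\bar\psi$. By (14) and (16), $\psi'$ is a $C\varepsilon$-trajectory, and it lies within $2\eta+C\varepsilon$ of $\bar\psi$. Initially,
$$\psi'(0)-\psi^{\tau_l\xi}(0)=\mathsf d_l\psi^0_\varepsilon+E\big(w^\xi(\cdot+\varepsilon\mathbf e_l)-w^{\tau_l\xi}\big).$$
On $K_i^\varepsilon$, with $i=(k,j)$, the argument of $E$ equals
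$$\big(e^{\delta\omega_{k+\mathbf e_l,j}}-I\big)\big(\mathsf d_l\psi^0_\varepsilon-\mathsf d_l\psi^0_\varepsilon(a_i)\big).$$
This is $O(\varepsilon^2)$, and its gradient is $O(\varepsilon)$. So the initial difference is $O(\varepsilon)$ in $\|\cdot\|_{1,\infty}$. Corollary 8, applied to $\psi^{\tau_l\xi}$ and $\psi'$, together with (14), gives (22).

For (23) at nonnegative times, (18) and Proposition 7 give $\|\partial_t\psi^\xi\|_{1,2}\le C$. For $s'$ close to $s$, the state at time $s'$ is a $C|s-s'|$-state at time $s$ and satisfies (12) there. Proposition 7 with exponent $2$, together with (7) and (14), gives (23) for nearby times, and hence for all nonnegative times. At negative times use (24) in place of the bound on $\partial_t\psi^\xi$.

**Step 2: the expected error is small in every cell.** Suppose that $\mathbf P(\mathcal G(t)^c)\le\varepsilon$. By (21), each $g_k(t,\cdot)$ extends from $\mathcal G(t)$ to a $C\delta$-Lipschitz function $G_k$ on the whole space, with values in $[0,2\eta]$. Put $\bar g_k=\mathbf EG_k$.

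The shift $\tau_l$ preserves the law of $\xi$. Hence (20), (22) and Minkowski's inequality give
$$\|\bar g\|_p\le C(\varepsilon+\delta),\qquad\|\bar g_{\cdot+\mathbf e_l}-\bar g\|_p\le C\varepsilon.$$
The multilinear interpolant of $\bar g$ on $\mathbb T$ therefore has $L^p$ norm at most $C(\varepsilon+\delta)$ and $W^{1,p}$ norm at most $C$. Since $p=2d$, the Gagliardo–Nirenberg inequality gives
$$\max_k\bar g_k\le C(\varepsilon+\delta)^{1/2}\le\eta/2$$
for small $\varepsilon$. Concentration then gives $\mathbf P(G_k>\eta)\le e^{-c_1/\delta^2}$, with $c_1>0$ independent of $k$, $t$, $\varepsilon$ and $\delta$.

**Step 3: induction in time.** If $\xi\in\mathcal G(t)$ and $\max_kg_k(t,\xi)\le\eta$, then (23) and continuity give $\xi\in\mathcal G(t')$ for $t'=\min(t+\varepsilon^d,T)$. So whenever $\mathbf P(\mathcal G(t)^c)\le\varepsilon$,
$$\mathbf P(\mathcal G(t')^c)\le\mathbf P(\mathcal G(t)^c)+\varepsilon^{-d}e^{-c_1/\delta^2}.$$

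At $t=-1$ there is no perturbation, and Proposition 7 and (7) give $\max_kg_k\le C\varepsilon^{1/2}$. The function $\|\xi\|_p$ is $\varepsilon^{1/2}$-Lipschitz. Hence $\mathbf P(\mathcal G(-1)^c)\le e^{-1/(2\varepsilon)}$.

Choose $c_0$ so small that $\delta^2\log N\le c_0$ implies $e^{-c_1/\delta^2}\le\varepsilon^{2d+2}$. There are at most $(T+2)\varepsilon^{-d}$ time steps. By induction, at each of them
$$\mathbf P(\mathcal G(t)^c)\le e^{-1/(2\varepsilon)}+(T+2)\varepsilon^2\le\varepsilon.$$

On $\mathcal G(T)$, the solution exists on $[0,T]$ and satisfies (12). By (24) and Corollary 8 it satisfies (19) with $p=2d$. The lower bound on the gaps and the estimate (4) follow as in the proof of Theorem B. ∎
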